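\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,mathrsfs}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathsf X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sa}{\mathsf a}
\newcommand{\y}{\mathbf y}
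\newcommand{\fd}{\mathfrak d}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\an}[1]{\llbracket #1\rrbracket}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[The plasma--vacuum interface]{A necessary and sufficient condition for well-posedness of the plasma--vacuum interface problem in ideal compressible magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a compressible ideal plasma which is separated from a conducting wall by a vacuum, in three dimensions, with no symmetry and no surface tension. We determine exactly the smooth data near which this free boundary problem is locally well-posed. The condition concerns only the points of the interface where the plasma and vacuum magnetic fields are collinear. At such a point let $a$ be the Rayleigh--Taylor coefficient, and let $\D$ be an explicit discriminant which compares the relative shear of the two fields with their relative rotation in time. The problem is well-posed if and only if $\D<0$ or $a+\sqrt{\D}>0$ at each of these points. In particular the Rayleigh--Taylor sign condition at the collinear points is sufficient, as conjectured by Trakhinin, but it is not necessary.
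\end{abstract}

\maketitle

\section{Introduction}
\subsection{Eulerian formulation}
Let the vessel $\Omega_w$ be a smooth bounded domain in $\R^3$, $\R^2\times\T$ or $\T^2\times\R$. The plasma fills a moving region $\Omega(t)\Subset\Omega_w$, in which
\begin{equation}\label{mhd}
\begin{cases}
D_t\rho+\rho\Div u=0,\qquad D_tS=0,\\
\rho D_tu+\nabla q=B\cdot\nabla B,\\
D_tB+B\Div u=B\cdot\nabla u,\qquad \Div B=0.
\end{cases}
\end{equation}
Here $D_t=\pa_t+u\cdot\nabla$, and $\rho,S,u,B$ are the density, entropy, velocity and magnetic field. The total pressure is $q=p(\rho,S)+\frac12|B|^2$, where $p$ is smooth, $p>0$ and $p_\rho>0$ for $\rho>0$. The density is positive up to the interface $\Gamma(t)=\pa\Omega(t)$, which moves with the fluid. In the vacuum $\Omega_v(t)=\Omega_w\setminus\overline{\Omega(t)}$ the fields obey
\begin{equation}\label{vac}
\curl H=0,\qquad \Div H=0,\qquad \pa_tH+\curl E=0 .
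\end{equation}
With $n$ the outer unit normal of $\Omega(t)$ or of $\Omega_w$, the boundary conditions are
\begin{equation}\label{bc}
\begin{aligned}
&q=\tfrac12|H|^2,\quad B\cdot n=H\cdot n=0,\quad n\times E=(u\cdot n)H&&\text{on }\Gamma(t),\\
&H\cdot n=0,\quad n\times E=0&&\text{on }\pa\Omega_w .
\end{aligned}
\end{equation}
This is the confinement model of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK}. Note that $H\ne0$ on $\Gamma(t)$, since $p>0$.

The equations for $E$ are solvable exactly when $\int_{\Omega_v(t)}H\cdot\theta\,dx$ is constant in time for each fixed curl-free field $\theta$ defined near $\overline{\Omega_v(t)}$. We may therefore drop $E$ and keep this conservation of flux.

\subsection{Lagrangian reformulation}
Fix a reference domain $\Omega$, with boundary $\Gamma$ and vacuum region $\Omega_v$. Let $\eta(t):\Omega\to\Omega(t)$ be the flow map, $\mathcal F=\nabla\eta$ its Jacobian matrix and $J=\det\mathcal F$. As in \cite{GW,Gu}, we integrate the transport equations:
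\[
\rho=\rho_0/J,\qquad S=S_0,\qquad B=\rho\,Y\eta,\qquad\text{where }Y=\y\cdot\nabla,\quad \y=B_0/\rho_0 .
\]
The field $Y$ is independent of $t$ and tangent to $\Gamma$. For $\eta$ near the identity, a fixed linear extension operator gives a map $\hat\eta$ of $\Omega_v$ which is the identity near the wall. Then $H$ is the unique curl-free field with
\begin{equation}\label{Hdef}
\int_{\hat\eta(\Omega_v)}H\cdot\theta\,dx=\int_{\Omega_v}H_0\cdot\hat\eta^*\theta\,dx\qquad\text{for all curl-free }\theta\in L^2,
\end{equation}
where $\theta$ is pulled back as a one-form. This is a Neumann problem together with a finite linear system, and $H$ does not depend on the extension. Problem \eqref{mhd}--\eqref{bc} becomes $\Phi(\eta)=0$, where
\begin{equation}\label{lag}
\begin{cases}
\Phi_1(\eta)=\pa_t^2\eta-Y(\rho Y\eta)+\rho^{-1}\mathcal F^{-T}\nabla q&\text{in }\Omega,\\
\Phi_2(\eta)=q-\frac12|H|^2\circ\eta&\text{on }\Gamma,
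\end{cases}
\qquad(\eta,\pa_t\eta)|_{t=0}=(\eta_0,u_0).
\end{equation}

A \emph{datum} is a smooth tuple $\fd=(\eta_0,u_0,\rho_0,S_0,B_0,H_0)$, with $\eta_0$ near the identity, $\rho_0>0$ on $\overline\Omega$, and $B_0$, $H_0$ divergence free and tangent to the boundaries. Varying $\eta_0$ varies the initial domain. For one given datum we relabel so that $\eta_0=\mathrm{id}$. The equation $\Phi_1=0$ determines the Taylor series of $\eta$ at $t=0$. The datum is \emph{compatible} if this series satisfies $\Phi_2=0$ to infinite order, which is necessary for the existence of a smooth solution.

\subsection{Previous works}
Trakhinin \cite{T10} proposed two stability conditions for this problem: non-collinearity, $B\times H\ne0$ on the interface, and the Rayleigh--Taylor sign condition $a>0$, where
\begin{equation}\label{adef}
a=-\pa_n\big(q-\tfrac12|H|^2\big).
\end{equation}
Under the first, Secchi and Trakhinin \cite{ST} solved the nonlinear problem in a slab driven by a wall current. Under the second, Trakhinin and Wang \cite{TW1} solved it for $H\equiv0$; see also Lindblad and Zhang \cite{LZ}. Surface tension is treated in \cite{TW2}, and two space dimensions in \cite{MSTTY}. In \cite{T16} Trakhinin showed that the problem with frozen coefficients is ill-posed exactly when both conditions fail, and conjectured that the nonlinear problem is well-posed if $a>0$ wherever $B\times H=0$. A recent account of the subject is in \cite{STW}.

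For incompressible plasmas, the non-collinear case is due to Sun, Wang and Zhang \cite{SWZ} and Liu and Xin \cite{LX}. The sign condition with $H\equiv0$ is treated by Hao and Luo \cite{HL1} and Gu and Wang \cite{GW}, and an ill-posedness example is in \cite{HL2}. Gu \cite{Gu}, whose paper is our starting point, proved well-posedness under Trakhinin's mixed condition for axisymmetric flows with an azimuthal vacuum field. In that class the direction of $H$ is carried by the flow. In general it is not, and this produces a term which the energy does not control, as noted in \cite{T16,LX}.

Our criterion is modelled on the theory of scalar hyperbolic operators with double characteristics. Its two alternatives correspond to effective hyperbolicity and to the strict Ivrii--Petkov--H\"ormander condition \cite{IP,H77,Ni}. Transitions between the two types are known to be delicate \cite{BN}, and we make no assumption on them. The stabilizing effect of a rotating field is an old idea in plasma physics \cite{Tr}.

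\section{Main Result}
Call $(x,\xi)$ a \emph{degenerate direction} if $x\in\Gamma(0)$, $\xi$ is a unit tangent vector at $x$, and $\xi\cdot B=\xi\cdot H=0$. Such directions exist exactly at the collinear points. With $[B,H]=B\cdot\nabla H-H\cdot\nabla B$, set
\begin{equation}\label{Ddef}
\D=\big(\xi\cdot[B,H]\big)^2-\rho\,\big(\xi\cdot(D_tH-H\cdot\nabla u)\big)^2 .
\end{equation}
At $t=0$ this is determined by the datum, since \eqref{Hdef} gives $\pa_tH$. Our condition is:
\begin{equation}\label{S}
\text{at every degenerate direction, either }\ \D<0,\ \text{ or }\ \D\ge0\text{ and }a+\sqrt{\D}>0 .
\end{equation}

\begin{definition}\label{wp}
Problem \eqref{lag} is \emph{well-posed near} a compatible datum $\fd$ if there are $T>0$, $r\in\mathbb N$, $C>0$ and a $C^\infty$ neighborhood $\mathcal U$ of $\fd$ in the set of compatible data such that:
\begin{enumerate}
\item each datum in $\mathcal U$ has a unique solution $\eta\in C^\infty([0,T]\times\overline\Omega)$;
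\item the solution map is continuous on $\mathcal U$ for the $C^\infty$ topologies;
\item $\|\eta'-\eta''\|_{C^0}\le C\|\fd'-\fd''\|_{C^r}$ for all $\fd',\fd''\in\mathcal U$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main1}
If a compatible datum $\fd$ satisfies \eqref{S}, then \eqref{lag} is well-posed near $\fd$.
\end{theorem}

\begin{theorem}\label{main2}
If a compatible datum $\fd$ violates \eqref{S}, then \eqref{lag} is not well-posed near $\fd$. This remains true if the right side in (3) is replaced by $C\|\fd'-\fd''\|_{C^r}^{\theta}$ with $\frac12<\theta\le1$.
\end{theorem}

The results are stated for smooth data, and we do not compute the loss $r$. Theorem \ref{main2} asserts instability in the sense of Hadamard, in a form close to that of \cite{Me,LNT}. It does not exclude a smooth solution for an individual datum.

\begin{remark}
Where $B\neq0$, let $\vartheta$ be the angle between $B$ and $H$. At a collinear point,
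\[
\D=|H|^2\big((B\cdot\nabla\vartheta)^2-\rho(D_t\vartheta)^2\big).
\]
So $\D<0$ means that the collinear set travels along the field lines faster than the Alfv\'en speed. For axisymmetric data with $H=Cr^{-1}e_\theta$, both vectors in \eqref{Ddef} are parallel to $H$, and $\D=0$. For these data \eqref{S} is the condition used in \cite{Gu}.
\end{remark}

\begin{remark}
Take a polytropic gas in the slab $\T^2\times(-1,1)$, with $\T=\R/2\pi\mathbb Z$, between two flat walls. Let $H=(2,0,0)$ and $B=(1,\sin x_1,0)$, and let $u=(0,U\sin x_1,0)$ on the interface. By Lemma \ref{compat} below there are such compatible data with any prescribed $a$. On the lines $\sin x_1=0$ we have $\D=4(1-\rho U^2)$. The problem is thus well-posed if and only if, at each point of these lines, $\rho U^2>1$ or $a>-2\sqrt{1-\rho U^2}$. Freezing the coefficients misses this threshold.
\end{remark}

\subsection{Strategy of the proof}
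At frequency $\lambda=h^{-2}$, the normal displacement $f$ in the linearized problem behaves like a solution of
\[
(\X^2+\rho^2k^2-\rho\tau^2+a|\xi|)f=0 .
\]
Here $\tau$, $k$, $\X$ are $-ih$ times the derivatives in time, along $B/\rho$ and along $H$, and $\xi$ is the frequency divided by $\lambda$. The operators $\tau$ and $k$ commute, but their commutators with $\X$ have size one. For this reason the usual energy method only gives the growth $e^{Ct/h}$.

We estimate instead the wave action, that is, the energy divided by the time frequency. Its balance law for the full system has a single bad term, a flux through $\tau=0$, which lives on the interface. This flux is almost constant along a family of lines in the $(\tau,k)$ plane. If $\D>0$, the lines run into the elliptic region, so the flux is negligible, and the uncertainty principle supplies the term $\sqrt{\D}$. If $\D<0$, then $\X$ is monotone along all waves of the system, and a Morawetz estimate bounds the flux. Near $\D=0$ we move the flux along the lines in dyadic steps. At each step the Morawetz estimate loses a fixed power and an Agmon estimate gains an arbitrary power.

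The resulting linear estimate is used in a Newton iteration. For Theorem \ref{main2} we build wave packets from the ground state of a moving harmonic oscillator.

\section{Preliminary}
\subsection{Notation}
Put $Q=\R\times\Omega$ and $\Sigma=\R\times\Gamma$. Near $\Gamma$, $x_3$ is the distance to $\Gamma$, $n=-\nabla x_3$ and $\zeta_n=\zeta\cdot n$. The letter $Z$ stands for a \emph{tangential} field, that is, $\pa_t$ or a smooth field on $\overline\Omega$ tangent to $\Gamma$. We fix a finite generating family of them and write $Z^I$ for products. The corresponding conormal Sobolev spaces are $H^s_b(Q)$. We write $\|\cdot\|$ and $\ip{\cdot,\cdot}$ for $L^2$ norms and products, linear in the first slot. The class $\Psi^m$ consists of smooth bounded families, in $t$, of pseudodifferential operators of order $m$ and type $(1,0)$ on $\Gamma$. From now on $\xi$ denotes a covector on $\Gamma$.

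\subsection{Slow operators and norms}
Let $\lambda\ge1$ and $h=\lambda^{-1/2}$. A \emph{slow operator} on $\Sigma$ or $Q$ is a semiclassical pseudodifferential operator with parameter $h^2$, whose symbol has bounded derivatives and compact support in the fibre variables. On $Q$ we use $\log x_3$ as a coordinate near $\Gamma$, take symbols smooth up to $x_3=0$, and cut off kernels to $|\log(x_3/x_3')|\le1$. These are totally characteristic operators. We use the standard calculus, including the sharp G\aa rding inequality \cite[\S18.3]{H3}, \cite{Zw}. If $A$ is slow, so are $h^2ZA$ and $[Z,A]$. The trace of $Aw$ is a slow operator applied to the trace of $w$, and
\begin{equation}\label{bcomm}
[\pa_3,A]=A'+h^2A''\pa_3
\end{equation}
with $A',A''$ slow. On vector fields we let $A$ act separately on the normal and tangential parts near $\Gamma$, so that $(A\zeta)_n=A\zeta_n$ on $\Sigma$. A family $w$ is \emph{localized} if $w=Aw+O(h^\infty)$ for a slow $A$. On such families $h^2Z$ is bounded, modulo $O(h^\infty)$, and we treat it as slow.

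Put $\tau=-ih\pa_t$ and
\[
\an{w}=\|\ip{\tau}^{-1/2}w\| .
\]
Slow operators are bounded in this norm. Let $\Pi_\lambda=\chi(-ih^2\pa_t)\Pi'_\lambda$, where $\chi\in C_c^\infty$ equals $1$ near $0$, and $\Pi'_\lambda$ is a slow operator in the space variables which is microlocally the identity near the zero section. For large $\gamma$ put $\Delta_\gamma=\Pi_\gamma$ and $\Delta_\lambda=\Pi_\lambda-\Pi_{\lambda/2}$ for $\lambda=2\gamma,4\gamma,\dots$, and define
\[
\|w\|_s=\sup_{\lambda=2^j\gamma}\lambda^s\an{\Delta_\lambda w}.
\]
The same norm on $\Sigma$ is written $|w|_s$. By almost orthogonality, $\an{Aw}\ls\lambda^{-s}\|w\|_s$ if $A$ is slow and either $\lambda=\gamma$ or its symbol vanishes near the zero section. In the same way, smooth multipliers and $\Psi^0$ are bounded in these norms, and $\|w\|_{s+1}\simeq\gamma\|w\|_s+\sum\|Zw\|_s$. Finally, $\|\cdot\|_s$ lies between the norms of $H_b^{s-1}$ and $H^s_b$, with $\gamma$ counted as a derivative.

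\subsection{Commutator estimates}
For a spatial tangential field $X(t)$ let $\X=\frac h{2i}(X-X^*)$. This operator is self-adjoint, $h\X$ is slow on localized functions, and $[\X,A]$ is $h$ times a slow operator if $A$ is slow.

\begin{lemma}\label{comm}
Suppose that $W'$ is bounded and $e^{c|s|}\widehat{W''}(s)$ is integrable for some $c>0$. Let $A$ be slow and $C$ a smooth matrix. On localized functions,
\begin{gather*}
[W(\X),A]=W'(\X)[\X,A]+O(h^2),\qquad W(\X+hC)=W(\X)+hCW'(\X)+O(h^2),\\
\|[b(\tau),W(\X)]\|\ls\|\widehat{b'}\|_{L^1},\qquad \|[b(\tau),[b(\tau),W(\X)]]\|\ls\|\widehat{b'}\|^2_{L^1}.
\end{gather*}
\end{lemma}
\begin{proof}
Up to a Jacobian, $e^{is\X}$ is composition with the flow of $X$ at time $sh$. Hence $e^{is\X}Ae^{-is\X}=A+is[\X,A]$ and $e^{is(\X+hC)}=(1+ishC)e^{is\X}$, with errors $O(s^2h^2e^{Ch|s|})$. Fourier inversion gives the first line. Taking $A=h\tau$ shows that $[\tau,W(\X)]$ is bounded, and one more commutation of the same formula bounds $[\tau,[\tau,W(\X)]]$. Fourier inversion for $b$ gives the second line.
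\end{proof}

\subsection{Compatible data}
\begin{lemma}\label{compat}
A datum with $\eta_0=\mathrm{id}$ and $q=\frac12|H|^2$ on $\Gamma$ can be made compatible by changing $\rho_0$ by $O(x_3^2)$ and $u_0\cdot n$ by $O(x_3)$. This changes neither $a$ nor $\D$. For data converging in $C^\infty$ to a compatible datum, the changes may be taken to tend to zero.
\end{lemma}
\begin{proof}
On $\Gamma$ we have $D_tq=-(\rho p_\rho+|B|^2)\pa_nu_n$ and $\rho D_tu_n=-\pa_nq$, up to terms without normal derivatives. Add $c(x')x_3^j$ to $u_0\cdot n$ if $j$ is odd, and to $\rho_0$ if $j\ge2$ is even. On $\Gamma$, at $t=0$, this changes $D_t^jq$ by a nowhere vanishing multiple of $c$. It does not change $D^i_tq$ for $i<j$, nor $\pa_t^i\eta$ for $i\le j$, and the latter determine the first $j$ time derivatives of $H$. So the conditions can be met one after another, and Borel's lemma realizes the resulting jets. The last claim holds because the Borel map is open.
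\end{proof}

\section{The linearized system}\label{lin}
Let $\eta$ be smooth, not necessarily a solution, and let $w$ be a variation of $\eta$. Following Alinhac \cite{Al}, we use the Eulerian variation $\pi=\delta q-w\cdot\mathcal F^{-T}\nabla q$ of the pressure. Put
\[
\zeta=J\mathcal F^{-1}w,\qquad f=\zeta_n|_\Gamma,\qquad M=\rho J^{-1}\mathcal F^T\mathcal F,\qquad \mu=J/(\rho p_\rho).
\]
Define $\sigma$ and $d$, linear functions of $(Y\zeta,\pi)$, by
\begin{equation}\label{sig}
\sigma=\rho M(Y\zeta+\y d),\qquad d=\mu(\pi-\y\cdot\sigma).
\end{equation}
We have $\delta\rho=-\rho J^{-1}\Div\zeta$ and $\delta B=\rho Yw-J^{-1}B\Div\zeta$. Hence $d=-\Div\zeta$ and $\sigma=\rho\mathcal F^T\delta B$, up to multiples of $\zeta$.

On $\Gamma$ let $X=\mathcal F^{-1}H\circ\eta$, a tangent field. Let $\mathfrak j$ be the area Jacobian of $\eta(t)|_\Gamma$ and $|\xi|_t$ the induced norm of covectors. The normal component of $w$ is $f/\mathfrak j$. By \eqref{Hdef}, the Eulerian variation $H'$ of $H$ is curl-free, and $\int H'\cdot\theta=\int_\Gamma f\,(H\cdot\theta)\circ\eta$ for curl-free $\theta$. Splitting $H'$ into a gradient and a harmonic field gives $H\cdot H'=XKX^*f+K_0f$. Here $K_0\ge0$ is smoothing, and $K\ge0$ is the Neumann-to-Dirichlet operator of the vacuum. It is a self-adjoint element of $\Psi^{-1}$ with principal symbol $\kappa=(\mathfrak j|\xi|_t)^{-1}$, and it depends continuously on $\eta\in C^\infty$ \cite[Ch.~12, App.~C]{Ta}.

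Let $\mathbb L(\eta)w$ be $\Phi'(\eta)w$ with one term removed from its second component, namely the derivative of $\Phi_2(\eta)$ along the tangential part of $w$. Thus $\mathbb L=\Phi'$ at a solution. After multiplying the first component by $\rho\mathcal F^T$, the equation $\mathbb Lw=F$ takes the form
\begin{equation}\label{L}
\begin{cases}
M\pa_t^2\zeta-Y\sigma+\nabla\pi=F_1&\text{in }Q,\\
\Div\zeta+d=F_2&\text{in }Q,\\
\pi-\A f=F_3&\text{on }\Sigma,
\end{cases}
\qquad \A=a/\mathfrak j+XKX^*+K_0,
\end{equation}
with $F_2=0$, up to \emph{lower order terms}. By these we mean smooth linear combinations of $\zeta,\pa_t\zeta,Y\zeta,\pi$ in the first equation, and of $\zeta$ in the second. We note that
\begin{equation}\label{module}
\A,\quad\pa_t\A,\quad[\A,\Psi^1]\quad\text{lie in }\ \Psi^0X+\Psi^0 .
\end{equation}

A \emph{basic state} consists of $(\rho_0,S_0,B_0,H_0)$, a smooth $\eta$ defined for all $t\in\R$, and a smooth function $a$ on $\Sigma$, which we now treat as an independent coefficient. For $|t|\ge1$ we require that it does not depend on $t$ and that $a>0$. On $\R\times(T^*\Gamma\setminus0)$ define
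\[
\alpha=\xi\cdot\pa_tX,\qquad\beta=\xi\cdot[Y,X],\qquad\sa=a|\xi|_t,\qquad\D=\rho^2\beta^2-\rho\alpha^2 .
\]
At a degenerate direction this agrees with \eqref{Ddef}. The state is \emph{stable} if the open sets
\begin{gather*}
\cO_0=\{(\xi\cdot X,\xi\cdot\y)\ne0\},\qquad \cO_1=\{\D<0\},\\
\cO_2=\{\D>0,\ \sa+\sqrt{\D}>0\},\qquad\cO_3=\{\sa>0\}
\end{gather*}
cover $\R\times(T^*\Gamma\setminus0)$. This is \eqref{S} at each time, and it is an open condition.

\section{A priori estimates with the condition \eqref{S}}\label{apriori}
We multiply the unknowns by $e^{-\gamma t}$, so that $\pa_t$ in \eqref{L} becomes $\pa_\gamma=\pa_t+\gamma$. With $\sD=(\gamma,\pa_t,Y)$, set
\begin{align*}
\fN_s&=\|\sD\zeta\|_s+\|\pi\|_s+|f|_s+|Xf|_{s-1/2}+|\sD f|_{s-1/2},\\
\fS_s&=\|F_1\|_s+\|\sD F_2\|_s+|F_3|_{s+1/2}.
\end{align*}

\begin{theorem}\label{basic}
Fix a stable basic state and $s\in\R$. There is $\gamma_0$ such that, for all basic states in a $C^\infty$ neighborhood of the given one, all $\gamma\ge\gamma_0$ and all $(\zeta,\pi)\in C_c^\infty(\overline Q)$,
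\[
\gamma^{1/2}\fN_s\le\fS_s .
\]
\end{theorem}

Lower order terms change $\fS_s$ by at most $C\fN_s$, so they may be added at the cost of a factor $2$. By density the estimate extends to $H^m(Q)$ for large $m$.

We argue by contradiction. Suppose that there are states converging in $C^\infty$ to the given one, numbers $\gamma\to\infty$, and solutions with $\fN_s=1$ and $\fS_s\le\gamma^{1/2}$. We omit the index of the sequence and pass to subsequences freely. The symbols $O$ and $o$ refer to this sequence.

\subsection{Reduction to one frequency}
\begin{lemma}\label{loc}
One can choose $\lambda=h^{-2}\ge\gamma$ so that, after replacing $(\zeta,\pi)$ by $\lambda^s\Delta_\lambda(\zeta,\pi)$,
\begin{gather}
\an{\sD\zeta}+\an\pi+\an f+\an{\X f}+\an{h\sD f}\simeq1,\label{norm}\\
\an{F_1}+\an{\sD F_2}+h^{-1}\an{F_3}\ls\gamma^{1/2}.\label{src}
\end{gather}
The upper bounds persist if we apply a further slow operator whose symbol vanishes near $\xi=0$.
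\end{lemma}
\begin{proof}
Choose $\lambda$ at which the largest term of $\fN_s$ is nearly attained. Commuting $\sD$ and $X$ with $\Delta_\lambda$ costs $O(\gamma^{-1}+h)$, which gives \eqref{norm}.

Let $A$ be slow. In $\Div\zeta$ the only derivative which is not tangential is $\pa_3\zeta_n$. So \eqref{bcomm} gives
\[
[\Div,A]\zeta=A'\zeta+h^2A''\Div\zeta,\qquad[\nabla,A]\pi=A'\pi+h^2A''\nabla\pi .
\]
We substitute $\Div\zeta$ and $\nabla\pi$ from \eqref{L}. Commutators with the coefficients gain $h^2$, and $h^2\sD$ is bounded after $A$. Thus all new terms in $F_1$ and $\sD F_2$ are $O(1)$.

On $\Sigma$, the family $\lambda(1-\Pi'_\lambda)$ is bounded in $\Psi^1$. By \eqref{module}, $[\A,\Pi'_\lambda]\in h^2(\Psi^0X+\Psi^0)$. By Taylor's formula in $t$, the commutator of $\A$ with $\chi(-ih^2\pa_t)$ is a bounded operator times $h^2\pa_t\A$, plus $h^4$ times an operator of order one. Frequencies far from $\lambda$ contribute $O(h^\infty)$. So the new term in $F_3$ is $O(h)$. Away from $\xi=0$ the operator $h^{-2}K$ is slow, and the last claim follows from $[\X,A]=O(h)$.
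\end{proof}

From now on all functions are localized. We put
\[
\eps=h\gamma,\qquad\fr=h\gamma^{1/2},\qquad\text{so that}\qquad h\le\fr=o(\eps),\quad\fr^2=h\eps .
\]

\subsection{The action identity}
Let $v=\pa_\gamma\zeta$ and $U=(v,\sigma,\pi)$. Applying $\pa_\gamma$ to \eqref{sig} and to the second equation of \eqref{L}, we get the symmetric system
\begin{equation}\label{sym}
A_0\pa_\gamma U+A_1YU+(\nabla\pi,0,\Div v)=O(\gamma^{1/2})\quad\text{in the norm }\an\cdot .
\end{equation}
Here $A_1U=-(\sigma,v,0)$ and
\begin{equation}\label{speed}
A_0U\cdot U=Mv\cdot v+(\rho M)^{-1}\sigma\cdot\sigma+\mu(\pi-\y\cdot\sigma)^2,\qquad\text{so that}\quad\pm A_1\le\sqrt\rho\,A_0 .
\end{equation}
Only $A_0$ depends on $t$. If $g=g(\tau)$ is a symbol of order $-1/2$, then $\|[g,A_0]\pa_\gamma U\|\ls1+\eps\ls\gamma^{1/2}$. Hence $gU$ satisfies \eqref{sym} with an error $O(\gamma^{1/2})$ in $L^2$.

Let $m$ be smooth, odd and nondecreasing, with $m'(0)>0$ and $\supp m'\subset[-\tau_0,\tau_0]$. The small constant $\tau_0$ is fixed in Section \ref{fluxsec}. Take $g=(m(\tau)/\tau)^{1/2}$ and multiply the system for $gU$ by $hgU$. Since $hv_n=(i\tau+\eps)f$ on $\Sigma$, we obtain
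\begin{equation}\label{action}
\eps\ip{A_0gU,gU}+\eps\re\ip{g\A f,gf}+\im\ip{\A f,mf}=O(\fr).
\end{equation}

\begin{proposition}\label{key}
There is $c>0$ such that
\begin{gather}
\re\ip{g\A f,gf}\ge c\big(\an f^2+\an{\X f}^2\big)-o(1),\label{key1}\\
\im\ip{\A f,mf}=o(\eps).\label{key2}
\end{gather}
\end{proposition}

The proof occupies us until Section \ref{fluxsec}. By \eqref{module} and Taylor's formula in $t$, both $\|\ip\tau[g,\A]f\|$ and $\im\ip{\A f,mf}=\frac1{2i}\ip{[m,\A]f,f}$ are $O(1)$. Since $K\ge0$ is elliptic and $f$ is localized,
\begin{equation}\label{Kcoer}
\an{\X f}^2\ls\ip{XKX^*gf,gf}+\an f^2+O(h^\infty).
\end{equation}
If $\eps\to\infty$, then $\an f\ls1/\eps\to0$ by \eqref{norm}, and the proposition follows.

\emph{We assume from now on that $\eps$ is bounded.} Then $\fr\ls h^{1/2}$ and $\lambda>\gamma$. Write $f=f_0+f_1$, where $f_0=\Op(\chi_0)f$ for a fixed cutoff $\chi_0\in C_c^\infty(T^*\Gamma\setminus0)$, and $f_1$ is microlocalized in $|\tau|\ge c/h$. By \eqref{norm}, $\an{f_1}=O(h)$.

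We use the same letter for a symbol such as $\alpha,\kappa,\sa$ and for the slow operator it defines. With $k=\frac h{2i}(Y-Y^*)$ we have, up to $O(h^2)$,
\begin{equation}\label{heis}
[\tau,k]=0,\qquad[\tau,\X]=-i\alpha,\qquad[k,\X]=-i\beta .
\end{equation}
Also $\A f_0=\kappa(\X^2+\sa)f_0+O(h)$. For any symbol $g$ of order $-1/2$ we have $[g,\X]=-i\alpha g'$ up to $O(h)$, and therefore
\begin{equation}\label{gA}
g\A f_0=\kappa\big((\X^2+\sa)g-2i\alpha\X g'-\alpha^2g''\big)f_0+h\X\ip\tau^{-1}r_1+hr_2,
\end{equation}
with $r_1,r_2$ bounded in $L^2$. The term $r_1$ comes from $[g,\kappa]$.

\subsection{The interface equation}
\begin{lemma}\label{scalar}
Let $P=\X^2+\sa+\rho^2k^2-\rho(\tau-i\eps)^2$. Then
\begin{equation}\label{P}
Pf_0=\fr\sum_{i+j\le2}\tau^ik^jr_{ij},\qquad\an{r_{ij}}\ls1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the Lie derivative along $Y$ on vector densities. It differs from $Y$ by a matrix and commutes with $\Div$ and with the normal trace. By \eqref{sig}, the first equation of \eqref{L} reads
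\begin{equation}\label{zeq}
\mathbf z+M^{-1}\nabla\pi=M^{-1}F_1+\text{lower order terms},\qquad\mathbf z=(\pa_\gamma^2-\rho\mathcal L^2)\zeta-\rho\y\,Yd .
\end{equation}
Since $\Div\zeta=F_2-d$, the function $\Div\mathbf z$ is a sum of terms $\sD^jr$ with $j\le2$ and $\an r\ls1$. On $\Sigma$ we have $h^2\mathbf z_n=(\rho k^2-(\tau-i\eps)^2)f+O(h)$.

Call an operator from $\Sigma$ to a collar of $\Sigma$ a \emph{layer operator} if, for each $x_3$, it is slow on $\Gamma$ with a symbol which is a Schwartz function of $x_3/h^2$. Layer operators have norm $O(h)$. The class is stable under $h^2\nabla$ and under commutation with tangential fields. Let $\mathcal E$ have the symbol $\rho\chi_0e^{-\Lambda x_3/h^2}$, where $\re\Lambda>0$ and $\Lambda$ is the characteristic root of $\Div M^{-1}\nabla$ at $x_3=0$. Then $h^2\Div M^{-1}\nabla\mathcal E$ is a layer operator. Moreover $h^2n\cdot M^{-1}\nabla\mathcal E$ has principal symbol $\chi_0/\kappa$ on $\Sigma$, because $M^{-1}=\rho^{-1}J\mathcal F^{-1}\mathcal F^{-T}$.

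Multiply \eqref{zeq} by $h^2\nabla\mathcal E\varphi$, with $\varphi$ a test function, and integrate by parts on the left. The boundary terms equal $\ip{Pf_0+O(\fr),\varphi}$, because $\pi=\A f+F_3$. The interior terms are the pairing of $\varphi$ with $h^2\mathcal E^*\Div\mathbf z$ and with terms of size $O(\fr)$. Commuting $h\sD$ to the left of $\mathcal E^*$ gives \eqref{P}.
\end{proof}

Let $L$ run over the powers of two with $2\le L\le L_*$, where $L_*\simeq h^{-\delta_*}$. A symbol is \emph{tempered of level $L$} if its derivatives of order $j$ are bounded by $C_jL^{C(1+j)}$, and it is supported in a fixed compact set on which $\xi\ne0$. All exponents $C$ below are independent of $\delta_*$. We take $\delta_*>0$ so small that all powers $L^C$ that occur are at most $h^{-1/10}$. The calculus then applies to tempered symbols, with error terms multiplied by $L^C$.

\subsection{Morawetz estimates}
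Let $0\le\chi\le1$ be a compactly supported symbol on $\R\times(T^*\Gamma\setminus0)$. Put $f_\chi=\Op(\chi)f_0$ and $g_R=(1+\tau^2/R^2)^{-1/4}$.

\begin{lemma}\label{mor}
Let $c_0>0$. In (a) and (b), $\varpi$ is a positive function of the form $c/\cosh(c'x+c'')$ and $R$ is any sufficiently large number.
\begin{enumerate}
\item[(a)] If $\chi$ is fixed and supported in $\cO_1$, then
\[
\an{f_\chi}^2\ls\eps,\qquad\|\varpi(\X)g_Rf_\chi\|^2\le C\eps/R+o(\eps).
\]
\item[(b)] If $\chi$ is fixed and supported in $\{\sa\ge c_0,\ |\alpha|\ge c_0,\ \D\le\delta\}$, with $\delta>0$, then
\[
\|\varpi(\X)g_Rf_\chi\|^2\le C(R^{-2}+\delta R)+o(1),
\]
where $C$ and $\varpi$ do not depend on $\delta$ or $\chi$.
\item[(c)] If $\chi$ is tempered and supported in $\{\sa\ge c_0,\ \D\le-c_0L^{-2}\}$, then $\an{f_\chi}^2\ls\eps L^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case $\alpha\ne0$ on $\supp\chi$. Splitting $\chi$ and changing the sign of $X$, we may assume $\alpha>0$. In this proof the constants in $O(h)$ and $O(\fr)$ may depend on $\chi$, $R$ and $W$. In case (c) they are polynomial in $L$ and $R$.

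\emph{Step 1: localization.} Extend $X$ to a tangential field on $\overline\Omega$. Let $\xi_0$ and $\xi_3$ be the slow variables dual to $t$ and $\log x_3$. Apply to $(\zeta,\pi)$ a slow operator with symbol $\chi\chi_0$ times a cutoff to
\[
x_3+|\xi_3|+|\xi_0|+|\xi\cdot\y|\le\delta' .
\]
We take $\delta'$ a small constant in (a), $\delta'=\delta$ in (b), and $\delta'$ a small multiple of $L^{-2}$ in (c). Then apply $g_R$, and call the result $U_R=(v_R,\sigma_R,\pi_R)$, $f_R$. By Lemma \ref{loc}, $U_R$ satisfies \eqref{sym} in $L^2$. Since $\an{\tau f}+\an{kf}\ls1$, we have $f_R=g_Rf_\chi+O(h)$ and $\|f_R\|\ls1$. Also
\[
\|U_R\|^2+\|\X f_R\|^2+\|\tau f_R\|^2\le CR,
\]
where $C$ is independent of a fixed $\chi$ far along the sequence, and is replaced by $L^C$ in (c).

\emph{Step 2: interior terms.} Let $W$ be one of the functions
\[
W_1(x)=\big(1+e^{\nu(x+\nu)}\big)^{-1},\qquad W_2(x)=-\arctan x,
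\]
where $\nu$ is a large constant. Put $\varpi=\sqrt{-W'}$ and $\widetilde W=xW$. These functions are always evaluated at $\X$.

Let $\mathcal L_X$ be the Lie derivative, acting on $v$ as a vector density and on $\pi$ as a function. Multiply the system by $hW(-ih\mathcal L_X)U_R$ and take real parts. The flow of $X$ commutes with $\nabla$, $\Div$ and the traces, and preserves the natural pairings. So the last term of \eqref{sym} contributes exactly
\[
\mathfrak B=\re\ip{W(-ih\mathcal L_X)\pi_R,(i\tau+\eps)f_R}_{\Sigma}.
\]
Now $-ih\mathcal L_X=\X+hC$. By Lemma \ref{comm} and \eqref{heis}, the other terms give, up to $O(\fr)$,
\[
\eps\re\ip{A_0U_R,WU_R}+\mathcal I,\qquad\mathcal I=\tfrac12\re\ip{\mathcal N\varpi U_R,\varpi U_R}.
\]
Here $\mathcal N$ is $\alpha A_0+\beta A_1$ plus matrix multiples of $h^2\pa_t$ and $h^2Y$, which come from $[\X,A_0]$ and from $C$. On the support of our cutoff its symbol is $\alpha A_0+\beta A_1+O(\delta')$. The cutoff commutes with $\varpi$ up to $O(h)$. By \eqref{speed} and the sharp G\aa rding inequality we get, up to $O(h)$,
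\begin{equation}\label{I}
\mathcal I\ge c\|\varpi U_R\|^2\ \text{ in (a)},\qquad\mathcal I\ge-C\delta R\ \text{ in (b)},\qquad\mathcal I\ge0\ \text{ in (c)}.
\end{equation}

\emph{Step 3: the boundary term.} Let $G_1=g_R'/g_R$, $G_2=g_R''/g_R$ and $\vartheta=g_R^2$. Note that $-2\tau G_1=1-\vartheta^2$. We use \eqref{gA}. Its remainders contribute $O(h)$, because $\ip\tau^{-1}\widetilde W\tau f_R$ is bounded. As $xW'$ is bounded, we may also replace $-ih\mathcal L_X$ by $\X$. Thus
\[
\mathfrak B=\re\big\langle W\kappa(\X^2+\sa-2i\alpha\X G_1-\alpha^2G_2)f_R,(i\tau+\eps)f_R\big\rangle+O(\fr).
\]
Put $f'=\sqrt{\alpha\kappa}\,f_R$. Again because $xW'$ is bounded, $W\kappa(\X^2+\sa)f_R=\mathcal Tf_R+O(h)$, where
\[
\mathcal T=\X\re(W\kappa)\X+\re(W\kappa\sa)
\]
is self-adjoint. Its pairing with $i\tau f_R$ has real part
\[
-\tfrac h2\ip{(\pa_t\mathcal T)f_R,f_R}=\tfrac12\re\ip{\varpi^2(\X^2+\sa)f',f'}-\ip{\widetilde Wf',f'}+O(h).
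\]
In the terms with $G_1$ and $G_2$ we move $\tau$ to the left factor and commute it through the function of $\X$. This produces $\re\ip{\widetilde W(1-\vartheta^2)f',f'}$ and two kinds of remainders. The first kind contains the factor $G_2=O(R^{-2})$ and otherwise only bounded operators. The second kind has the form $\im\ip{A\psi(\X)b(\tau)f_R,f_R}$, with $A$ slow and self-adjoint, $\psi\in\{W,\widetilde W,\widetilde W'\}$ and $b\in\{G_1,\tau G_2\}$. These are commutators, and $\|\widehat{b'}\|_{L^1}\ls R^{-2}$. So all remainders are $O(R^{-2})\|f_R\|^2+O(h)$. By the double commutator bound, $\re(\widetilde W\vartheta^2)=\vartheta\widetilde W\vartheta+O(R^{-2})$. We arrive at
\begin{equation}\label{M}
\eps\mathcal E_W+\mathcal I+\tfrac12\re\ip{\varpi^2(\X^2+\sa)f',f'}-\ip{\widetilde W\vartheta f',\vartheta f'}\le CR^{-2}\|f_R\|^2+O(\fr),
\end{equation}
where $\mathcal E_W=\re\ip{A_0U_R,WU_R}+\ip{\mathcal Tf_R,f_R}$.

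For $W_2$ we have $\widetilde W\le0$ and $\varpi^2=\ip x^{-2}$. For $W_1$ we have $\varpi^2=\nu W(1-W)$, so $W\le2\varpi^2/\nu$ for $x\ge-\nu$, and $\widetilde W\le\psi/\nu$ with $\psi=\ip x^2\varpi^2$. With $\vartheta_1=\tau\vartheta/R$ we have $\vartheta^2+\vartheta_1^2=1$, hence $\vartheta\psi\vartheta+\vartheta_1\psi\vartheta_1=\psi+O(R^{-2})$. Therefore, for $W_1$,
\begin{equation}\label{W1}
\ip{\widetilde W\vartheta f',\vartheta f'}\le\nu^{-1}\|\ip\X\varpi f'\|^2+CR^{-2}\|f_R\|^2+O(h).
\end{equation}

\emph{Step 4: cases (b) and (c).} In (b) take $W_1$, with $\nu$ large in terms of $c_0$. Then $\mathcal E_W\ge-O(h)$, and \eqref{I}--\eqref{W1} give the claim. In (c) take $W_2$. Here $\alpha\gtrsim1/L$, so
\[
(c/L-CR^{-2})\|f_R\|^2\ls\eps(LR)^C .
\]
We choose $R$ to be a large multiple of $L$.

\emph{Step 5: case (a).} Now we only know $\sa\ge-C_1$. Take $W_1$. The constants $c,c_1,C$ in this paragraph do not depend on $\nu$. By \eqref{sym}, $h^2\pa_3(v_R)_n$ is a combination of terms $h^2ZU_R$, up to $O(h)$. The trace inequality thus gives
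\[
\|\varpi(i\tau+\eps)f_R\|^2\le C\|\varpi U_R\|^2+O(h).
\]
On the other hand, by \eqref{heis},
\[
2\re\ip{\varpi^2\kappa f_R,(i\tau+\eps)f_R}\ge-\ip{(\varpi^2)'f',f'}-O(h),
\]
and $-(\varpi^2)'=\nu\,\mathrm{th}\,\varpi^2$ with $\mathrm{th}(x)=\tanh(\nu(x+\nu)/2)$. By the Cauchy--Schwarz inequality and \eqref{I},
\[
\mathcal I\ge c_1\ip{(\nu\,\mathrm{th}-1)\varpi^2f',f'}-O(h).
\]
Since $W(x^2-C_1)\ge-2C_1\varpi^2/\nu$ for large $\nu$, we also have $\eps\mathcal E_W\ge-C\|\varpi f'\|^2-O(h)$. Fix $\nu$ so large that
\[
\tfrac12(x^2-C_1)+c_1(\nu\,\mathrm{th}(x)-1)-C-\nu^{-1}\ip x^2\ge1\qquad\text{for all }x .
\]
This is possible: $\mathrm{th}\ge\frac12$ for $x\ge-\nu/2$, and $x^2\ge\nu^2/4$ otherwise.

With $\varpi_1=\sqrt{-W_1'}$, inequality \eqref{M} now gives
\begin{equation}\label{a1}
\|\varpi_1f'\|^2\le CR^{-2}\|f_R\|^2+O(\fr).
\end{equation}
For $W_2$, it gives $\ip{\ip\X^{-2}(\X^2-C_1)f',f'}\le C\eps R+CR^{-2}\|f_R\|^2+O(\fr)$. Adding a large multiple of \eqref{a1}, we find $\|f_R\|^2\le C\eps R$ for large $R$. Inserting this in \eqref{a1} proves (a).
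\end{proof}

\subsection{Estimates in the elliptic region}
To use functions of $k$ even where $Y$ vanishes, we add a variable $y\in\R$. Let $T_y=e^{iyk/h}$ be the unitary group of the flow of $Y$ on $\Gamma$. Fix a real $\chi_*\in C_c^\infty(\R)$ with $\int\chi_*^2=1$, and put
\[
\tilde f(t,y)=\chi_*(y)T_yf_0(t).
\]
This lift is an isometry. We conjugate all operators by $T_y$, which composes their symbols with the cotangent flow of $Y$, and we keep their names. Up to $O(h)$, $k$ becomes $-ih\pa_y$. Equation \eqref{P} and all bounds on $f_0$ carry over to $\tilde f$.

Write $z=(t,y,x,\xi)$. Let $\Op$ be a properly supported quantization of symbols $\psi(z,\tau,k)$, with parameter $h$ in $(t,y)$ and $h^2$ in $x$, which is self-adjoint for real symbols. Tempered symbols are now also required to be supported in $|\tau|+|k|\le L^C$. For them \eqref{heis} becomes
\[
[\Op(\psi),\X]=-i\Op(\V\psi)+O(hL^C),\qquad\V=\alpha\pa_\tau+\beta\pa_k .
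\]
Let $\Theta_s(z,\tau,k)=(z,\tau+s\alpha,k+s\beta)$ be the flow of $\V$, and put
\[
\omega=\sa+\rho^2k^2-\rho\tau^2,\qquad\J(\psi)=\re\ip{\X\tilde f,\Op(\psi)\tilde f},\qquad\|\varphi\|_\X=\|\varphi\|+\|\X\varphi\| .
\]
Thus $P-\X^2$ has symbol $\omega+\rho\eps^2+2i\eps\rho\tau$. A tempered symbol of level $L$ is \emph{deep} if $\omega\circ\Theta_s\ge c$ on its support for all $|s|\le L$, with a fixed $c>0$.

\begin{lemma}\label{agmon}
Let $\psi,\psi'$ be real and tempered of level $L$, with $\psi'=1$ on $\supp\psi$. Then
\begin{gather}
\|\Op(\psi)\tilde f\|_\X\ls L^C\big(\|\Op(\psi')\tilde f\|+\fr\big),\label{ell}\\
\big|\J(\V\psi)-2\eps\ip{\Op(\rho\tau\psi)\tilde f,\tilde f}\big|\ls\fr L^C\big(\|\Op(\psi')\tilde f\|_\X+h\big).\label{fluxid}
\end{gather}
Suppose that $\psi$ is deep. Let $\chi$ be a tempered cutoff in $(t,x,\xi)$ whose lift equals $1$ within distance $L^{-3}$ of the $z$-projection of $\supp\psi$. Then, for every $N$,
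\begin{equation}\label{deep}
\|\Op(\psi)\tilde f\|_\X\le C_N\big(L^{-N}\an{f_\chi}+\fr L^C\big),
\end{equation}
with an exponent $C$ independent of $N$.
\end{lemma}
\begin{proof}
Put $\varphi=\Op(\psi)\tilde f$. By \eqref{P},
\begin{equation}\label{Pphi}
P\varphi=i\big(\X\Op(\V\psi)+\Op(\V\psi)\X\big)\Op(\psi')\tilde f+O(\fr L^C).
\end{equation}
Pairing with $\varphi$ and taking real parts gives \eqref{ell}. Pairing \eqref{P} with $\varphi$ and taking imaginary parts gives \eqref{fluxid}; all remainders there are microlocalized in $\supp\psi$.

For \eqref{deep} we use Agmon's method \cite{Ag}. We need tempered cutoffs $0\le b_j\le1$, $1\le j\le N'$, with
\[
b_1=1\text{ on }\supp\psi,\qquad b_{j+1}=1\text{ on }\supp b_j,\qquad|\V b_j|\ls1/L,\qquad\omega\ge c/2\text{ on }\supp b_j .
\]
Let $l=L/(2N')$. Take the union of the images of the previous support under $\Theta_s$, $|s|\le l$, and a cutoff $b$ which equals $1$ on it and is supported within distance $L^{-C_2}/N'$ of it. Let $b_j$ be the average of $b\circ\Theta_{ls}$ against a smooth probability density on $|s|\le1$. All supports lie within distance $O(L^{1-C_2})$ of $\bigcup_{|s|\le L}\Theta_s\supp\psi$. So a large $C_2$, independent of $N'$, gives the required properties.

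For $\varphi_j=\Op(b_j)\tilde f$, G\aa rding's inequality and \eqref{Pphi} give
\[
\|\varphi_j\|_\X\ls L^{-1}\|\varphi_{j+1}\|_\X+\fr L^C .
\]
We iterate this and use \eqref{ell} at the last step.
\end{proof}

The same proof bounds $\|\Op(b_1)\tilde f\|_\X$, and $|\J(\psi)|\ls L^C\|\Op(b_1)\tilde f\|^2_\X+O(h^\infty)$. Recall that $h\le\fr\le\eps$ and $\fr^2=h\eps$. For a deep symbol $\psi$ of level $L$ we conclude that
\begin{align}
|\J(\V\psi)|&\ls\eps/L,\label{D1}\\
|\J(\psi)|&\ls\eps/L\qquad\text{if }L=L_*\text{ or }\an{f_\chi}^2\ls\eps L^C.\label{D2}
\end{align}

In the rest of this section, $\chi_L$ is a fixed cutoff function of $k/L^2$ which equals $1$ for $|k|\le L^2$ and $0$ for $|k|\ge2L^2$.

\subsection{The mass on the interface}
The sequence $\tilde f$ is bounded in $L^2$. Let $\fm$ be its semiclassical measure, so that $\ip{\Op(\psi)\tilde f,\tilde f}\to\int\psi\,d\fm$ for $\psi\in C_c^\infty$. In statements about $\fm$, the symbols are those of the limiting state.

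\begin{lemma}\label{mass}
The measure $\fm$ vanishes on $\cO_0\cup\cO_1\cup\cO_2$ and on $\{\alpha\ne0\}$. For a fixed real symbol $\psi$ with compact support over $\cO_1$, $\|\Op(\psi)\tilde f\|_\X^2=o(\eps)$.
\end{lemma}
\begin{proof}
\emph{The set $\cO_0$.} Here $h\X$ or $hk$ is elliptic, so \eqref{norm} gives
\begin{equation}\label{O0}
\an{f_\chi}=O(h)\qquad\text{if }\supp\chi\subset\cO_0 .
\end{equation}

\emph{The set $\cO_2$.} Here $\beta\ne0$. Put $\fc=\alpha/\beta$, $\ell=\tau-\fc k$ and $\varkappa=\sqrt{\D}/\beta$. Then $\fc^2<\rho$ and
\begin{equation}\label{alg}
\V\ell=0,\qquad\V(\varkappa k)=\sqrt{\D},\qquad\omega+2\rho\tau\ell=\sa+\rho\ell^2+\varkappa^2k^2 .
\end{equation}
Let $b\in C_c^\infty(\cO_2\times\R)$ be real, and put $\psi_L=b(z,\ell)\chi_L$ and $\varphi=\Op(\psi_L)\tilde f$. Since $\fc^2<\rho$, tempered symbols supported in $\{|\tau|\le|\fc k|+C,\ |k|\ge L^2\}$, over a compact subset of $\cO_2$, are deep for large $L$. This applies to $\V\psi_L$, to $\V(\ell\psi_L^2)$ and to $\ell(\psi_{2L}^2-\psi_L^2)$.

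Fix a large $L$. Summing \eqref{D1} from $L$ to $L_*$ and using \eqref{D2} at $L_*$, we get $\J(\V(\ell\psi_L^2))=O(\eps/L)$. By \eqref{fluxid},
\[
\int\rho\tau\ell\,\psi_L^2\,d\fm=O(1/L).
\]
By \eqref{Pphi} and \eqref{deep}, $\re\ip{P\varphi,\varphi}\le C/L+o(1)$. Adding these two relations and using \eqref{alg}, we find
\[
\|\X\varphi\|^2+\|\varkappa k\varphi\|^2+\int\sa\,\psi_L^2\,d\fm\le C/L+o(1).
\]
Expanding $\|(\X\pm i\varkappa k)\varphi\|^2\ge0$ shows that the first two terms add up to at least $\int\sqrt{\D}\,\psi_L^2\,d\fm-o(1)$. Letting $L\to\infty$ gives $\int(\sa+\sqrt{\D})b^2\,d\fm\le0$. So $\fm=0$ on $\cO_2$.

\emph{The remaining points.} By stability, a point outside $\cO_0\cup\cO_1\cup\cO_2$ has $\sa>0$ and $\D=0$. It is therefore enough to treat cutoffs $\chi$ as in Lemma \ref{mor}(a) and (b). Put $e=\eps$ in case (a) and $e=1$ in case (b), so that $\an{f_\chi}^2\ls e$. For a real $\psi\in C_c^\infty$ let $\varphi=g_R^{-1}\Op(\psi)^2\tilde f_\chi$. By \eqref{ell} in case (a), and by \eqref{norm} in case (b),
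\[
\|\ip\tau\varphi\|+\|\X\varphi\|\ls e^{1/2},
\]
uniformly in $R$ and $\delta$.

For $\Lambda\ge1$ let $\varphi'=(1-e^{-\X^2/\Lambda^2})\varphi$. Then $\|\varphi'\|\ls e^{1/2}/\Lambda$ and $\|\ip\tau\varphi'\|\ls e^{1/2}$. Hence $\|\ip\tau^{1/2}\varphi'\|\ls(e/\Lambda)^{1/2}$. Since $e^{-x^2/\Lambda^2}\le C_\Lambda\varpi(x)$,
\[
\|\Op(\psi)\tilde f_\chi\|^2=\ip{g_R\tilde f_\chi,\varphi}\le C_\Lambda e^{1/2}\|\varpi(\X)g_Rf_\chi\|+Ce\Lambda^{-1/2}.
\]
Divide by $e$, apply Lemma \ref{mor} and pass to the limit along the sequence. In case (a), let $R\to\infty$ and then $\Lambda\to\infty$. With \eqref{ell}, this gives the last assertion. In case (b), take $\chi=1$ on a given compact subset of $\{\sa>0,\alpha\neq0,\D=0\}$, and let first $\delta\to0$, then $R\to\infty$, then $\Lambda\to\infty$. This shows that $\fm$ vanishes over that set.
\end{proof}

\begin{proof}[Proof of \eqref{key1}]
By \eqref{norm}, the region $|\tau|+|k|\ge\Lambda$ contributes $O(1/\Lambda)$ to $\an{\tilde f}$. So Lemma \ref{mass} gives $\an{\alpha f_0}\to0$. By \eqref{gA} and the localization of $f_1$, it follows that $\ip{[g,\A]f,gf}\to0$.

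For small $c>0$, the part of $\{a/\mathfrak j\le2c\}$ over $\supp\chi_0$ is a compact subset of $\cO_0\cup\cO_1\cup\cO_2$. Hence $\ip{(a/\mathfrak j)gf,gf}\ge c\|gf\|^2-o(1)$. Now use \eqref{Kcoer} and $K,K_0\ge0$.
\end{proof}

\subsection{The flux}\label{fluxsec}
\begin{proof}[Proof of \eqref{key2}]
The operator $[m,\A]$ is microlocalized in $|\tau|\le\tau_0$, where $f_1$ is negligible. By \eqref{heis},
\[
\im\ip{\A f,mf}=-\sum_{i=0}^3\J(\phi^i)+O(h),\qquad\phi^i=b^i(z)\,\alpha\,m'(\tau).
\]
Here $b^i$ is $\kappa$ times a member of a partition of unity, with compact support in $\cO_i$; recall that $\alpha=0$ for $|t|\ge1$. We have $\sa\ge a_0>0$ on $\supp b^3$, and we fix $\tau_0$ so that $\rho\tau_0^2\le a_0/4$. By \eqref{O0}, $\J(\phi^0)=O(h)$. Let $\phi$ be one of the other three symbols.

\emph{Step 1: very large $k$.} Take cutoffs $b_0,b_1,\dots$ with bounded derivatives, supported in $|\tau|\le2\tau_0$, $|k|\ge L_*^2/2$, such that $b_0=1$ on the support of $\phi(1-\chi_{L_*})$ and $b_{j+1}=1$ on $\supp b_j$. Put $\varphi_j=\Op(b_j/k)\tilde f$ and $e_j=\|k\varphi_j\|+\|\X\varphi_j\|\ls1$. On these supports $\omega\simeq k^2$. By \eqref{P}, up to $O(h^\infty)$,
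\[
e_j^2\ls\re\ip{P\varphi_j,\varphi_j}\ls e_j\big(\fr+\|\varphi_{j+1}\|\big)\ls e_j\big(\fr+L_*^{-2}e_{j+1}\big).
\]
After finitely many steps $e_0\ls\fr$. So $\J(\phi(1-\chi_{L_*}))=O(\fr)$. It remains to prove that, for each large fixed $L_0$,
\begin{equation}\label{goal}
|\J(\phi\chi_{L_*})|\le C\eps/L_0+o(\eps),
\end{equation}
with $C$ independent of $L_0$. Sums over $L$ below run over $L_0\le L<L_*$.

\emph{Step 2: $\phi=\phi^1$.} Lemma \ref{mass} gives $\J(\phi\chi_{L_0})=o(\eps)$. The symbols $\phi(\chi_{2L}-\chi_L)$ are deep, and \eqref{D2} applies to them by Lemma \ref{mor}(a).

\emph{Step 3: $\phi=\phi^2$.} Here $\phi=\V\psi$, where $\psi=b^2(z)(m(\tau)-m(\ell))$ is supported in $|\tau|\le|\fc k|+\tau_0$. Thus
\[
\phi\chi_{L_*}=\V(\psi\chi_{L_0})+\sum_L\V\big(\psi(\chi_{2L}-\chi_L)\big)-\psi\V\chi_{L_*}.
\]
The first term contributes $o(\eps)$ by \eqref{fluxid} and Lemma \ref{mass}. The others are covered by \eqref{D1} and \eqref{D2}.

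\emph{Step 4: $\phi=\phi^3$.} We translate $\phi$ along $\V$ in the direction in which $\omega$ increases. For a symbol $b$ write $b^{[s]}=b\circ\Theta_{-s}$. Then
\begin{equation}\label{push}
b^{[s_1]}-b^{[s_2]}=\V\int_{s_1}^{s_2}b^{[s]}\,ds,\qquad\omega\circ\Theta_s=\omega+s\V\omega+s^2\D .
\end{equation}
Let $c_0=a_0/48$. Choose smooth functions $\theta,\iota$ with values in $[0,1]$, vanishing on $(-\infty,-c_0]$, such that $\theta(x)+\theta(-x)=1$ and $\iota=1$ on $[-c_0/2,\infty)$. Put
\[
\theta_L^\pm=\theta(\pm L\V\omega),\qquad\iota_L=\iota(L^2\D),\qquad\phi_L=\sum_\pm(\phi\chi_L\iota_L\theta_L^\pm)^{[\pm L]}.
\]
We have $\omega\ge\frac34a_0$ on $\supp\phi$. At a point of $\supp\phi$ where $\D\ge-c_0/L^2$ and $\pm\V\omega\ge-c_0/L$, formula \eqref{push} gives
\begin{equation}\label{ray}
\omega\circ\Theta_{\pm s}\ge\tfrac34a_0-3c_0-9c_0=\tfrac12a_0\qquad(0\le s\le3L).
\end{equation}
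For large $L$ the bound $\omega\circ\Theta_{\pm s}\ge a_0/2$ also holds, with both signs, at all points of $\supp\phi$ with $|k|\ge L^2$. In particular $\phi_L$ is deep. We claim that
\begin{equation}\label{tele}
\phi_L+\phi(\chi_{2L}-\chi_L)-\phi_{2L}=\V\psi_L+r_L
\end{equation}
with $\psi_L$ deep and
\[
r_L=\sum_\pm\big(\phi\chi_L(\iota_L-\iota_{2L})\theta_L^\pm\big)^{[\pm L]}+\phi(\chi_{2L}-\chi_L)(1-\iota_{2L}).
\]
Indeed, the left side of \eqref{tele} minus $r_L$ is the sum of the differences $b^{[s_1]}-b^{[s_2]}$ with
\begin{align*}
b&=\phi\chi_L\iota_{2L}\theta_L^{\pm}\theta_{2L}^{\pm'},&(s_1,s_2)&=(\pm L,\pm'2L),\\
b&=\phi(\chi_{2L}-\chi_L)\iota_{2L}\theta_{2L}^\pm,&(s_1,s_2)&=(0,\pm2L).
\end{align*}
In the first line with equal signs, the integral in \eqref{push} runs over $L\le\pm s\le2L$, and it is deep by \eqref{ray}. In all other cases \eqref{ray} holds with both signs, and the integral is deep again. This proves the claim.

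The symbol $r_L$ is deep and supported in $\{\D\le-c_0/(8L^2)\}$. By Lemma \ref{mor}(c), \eqref{D2} applies to it. Finally, \eqref{push} gives
\[
\phi\chi_{L_0}-\phi_{L_0}=\V\psi_0+\phi\chi_{L_0}(1-\iota_{L_0}),
\]
where $\psi_0$ has compact support and contains the factor $\alpha$, and the last symbol has compact support over $\cO_1$. By \eqref{fluxid} and Lemma \ref{mass}, both terms contribute $o(\eps)$. Adding the identities \eqref{tele}, we obtain
\[
\J(\phi\chi_{L_*})=o(\eps)+\sum_L\big(\J(\V\psi_L)+\J(r_L)\big)+\J(\phi_{L_*}).
\]
Now \eqref{goal} follows from \eqref{D1} and \eqref{D2}.
\end{proof}

\subsection{Proof of Theorem \ref{basic}}
By \eqref{action} and Proposition \ref{key}, $\an U+\an f+\an{\X f}\to0$. Then $\an{\sD\zeta}\to0$ by \eqref{sig}. The second equation of \eqref{L} gives $h^2\an{\pa_3\sD\zeta_n}\ls1$ near $\Gamma$. The trace inequality therefore yields $\an{h\sD f}^2\ls\an{\sD\zeta}\to0$. This contradicts \eqref{norm}.\qed

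\section{Solvability and higher order estimates}
In this section \eqref{L} includes its lower order terms.

\subsection{Normal derivatives}
Near $\Gamma$ write $\zeta=\zeta^\top+\zeta_n\mathbf n$, where $\mathbf n=M^{-1}n/(n\cdot M^{-1}n)$. Let $\mathbf U=(\zeta,\pa_\gamma\zeta,Y\zeta,\pi)$. Omitting the source terms and the smooth coefficients on the right, we have
\begin{gather}
\pa_3(\pi,\zeta_n,\pa_\gamma\zeta_n,Y\zeta_n)=Z^{\le1}\mathbf U,\label{n1}\\
\pa_3^2\pi=Z^{\le2}\mathbf U+\pa_3\mathbf U,\label{n2}\\
M^\top\pa_\gamma^2\zeta^\top-Y(M_1^\top Y\zeta^\top)=Z\pi+x_3Y^2\zeta_n+\mathbf U.\label{n3}
\end{gather}
The first line is read off from \eqref{L}. The second is the divergence of \eqref{zeq}, combined with the first. For the third, \eqref{sig} gives $\sigma=M_1Y\zeta$ plus a multiple of $\pi$, where
\[
M_1=\big((\rho M)^{-1}+\mu\,\y\otimes\y\big)^{-1}=\rho M-c\,M\y\otimes M\y
\]
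for a smooth function $c$. If $e\cdot n=0$, then $e\cdot M\mathbf n=0$ and $e\cdot M_1\mathbf n=O(x_3)$. Testing the first equation of \eqref{L} with such vectors gives \eqref{n3}, where $M^\top,M_1^\top$ are the positive definite restrictions of $M,M_1$. This is a wave equation along the integral curves of $Y$, and it needs no boundary condition.

\subsection{Solvability}
\begin{proposition}\label{solv}
For a stable basic state and sources in $C_c^\infty$, system \eqref{L} has a unique smooth solution which vanishes for $t\ll0$. If the sources vanish for $t<t_1$, so does the solution. It lies in $e^{\gamma t}H^m(Q)$ for $\gamma\ge\gamma_m$, where $\gamma_m$ is locally bounded as a function of the state.
\end{proposition}
\begin{proof}
Up to lower order terms, $\int_Q(F_1\cdot\zeta'-F_2\pi')-\int_\Sigma F_3f'$ equals
\[
\int_Q\big(-M\pa_t\zeta\cdot\pa_t\zeta'+\sigma\cdot Y\zeta'-d\,\pi'-\pi\Div\zeta'-\pi'\Div\zeta\big)+\int_\Sigma f'\A f .
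\]
By \eqref{sig} this form is symmetric. So the adjoint problem is again \eqref{L}, with other lower order terms. Time reversal preserves stability, and Theorem \ref{basic} applies to the adjoint problem with index $-s$.

By the Hahn--Banach theorem, for large $s$ and $\gamma$ there is a weak solution in $e^{\gamma t}H_b^{s-1}$. By \eqref{n1}, $\pi$ and $\zeta_n$ have traces. Green's formula gives the boundary condition, since the traces of $\pi'$ and $\zeta'_n$ are arbitrary. Normal derivatives are gained one at a time, at the cost of tangential ones: first for $\pi$ and $\zeta_n$ from \eqref{n1}, then for $\zeta^\top$ from \eqref{n3}. So the solution is in $e^{\gamma t}H^m$ if $s$ is large.

Take two such solutions with weights $\gamma\le\gamma'\le\gamma+1$. Their difference, multiplied by $(1+e^{(\gamma'-\gamma)t})^{-1}$, lies in $e^{\gamma t}H^m$ and solves the homogeneous system with bounded additional lower order terms. By Theorem \ref{basic} it vanishes. Thus the solution does not depend on $\gamma$ or $m$. Letting $\gamma\to\infty$ in the estimate with $s=1$ gives the support property. After a cutoff at large times, the same argument gives uniqueness.
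\end{proof}

\subsection{Higher order estimates}
We write $\|\cdot\|_{(j)}$ for $C^j$ norms.

\begin{proposition}\label{tame}
Fix a stable basic state. There is $r$ such that the following holds for all basic states within distance $1/r$ of it in $C^r$, and all $T\le1$. If $F$ is smooth for $t\le T$ and vanishes for $t<0$, then $\mathbb Lw=F$ has a unique solution with the same properties, and
\begin{equation}\label{low}
\|w\|_{(0)}\le C\|F\|_{(r)}.
\end{equation}
If, for some $N\ge1$ and all $j$, the $C^{r+j}$ norm of the state and $\|F\|_{(j)}$ are at most $C_jN^j$, then
\begin{equation}\label{high}
\|w\|_{(j)}\le C_j'N^{3j/2+r}.
\end{equation}
Each $C_j'$ depends only on finitely many $C_i$ and, in a locally bounded way, on the state for $t\ge1$.
\end{proposition}
\begin{proof}
Extend $F$ past $T$ by Seeley's operator and apply Proposition \ref{solv}. By the support property, $w$ does not depend on the extension for $t\le T$. For $t\ge1$ the coefficients are those of a stable state which is independent of time. By a cutoff and uniqueness, the weighted norms below are finite as soon as $\gamma$ exceeds the corresponding threshold for that state. We write $r_0$ for fixed integers, and take $r$ larger than all of them and so large that Theorem \ref{basic} applies with $s=1$.

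\emph{Tangential estimates.} Let $Z^I$ act by Lie derivatives, so that it commutes with $\nabla$, $\Div$ and the normal trace. Put $\fN^m=\sum_{|I|\le m}\fN_1(Z^I\zeta,Z^I\pi)$, and apply $Z^I$ with $|I|\le m$ to \eqref{L}. The commutators in $F_1$ and in $\sD F_2$ are combinations of $\sD Z^{I'}\zeta$ and $Z^{I'}\pi$ with $|I'|\le m$. If $|I'|=m-i$, the coefficient contains at most $i+r_0$ derivatives of the state. Extra factors of $\gamma$ occur only for $i\ge1$.

In $F_3$, the terms with a single commutator $[Z,\A]$ are bounded by $C\fN^m+C_\gamma\fN^{m-1}$, by \eqref{module}. For the others, regard $\A:H^1(\Gamma)\to L^2(\Gamma)$ as a smooth function of finitely differentiable coefficients, namely $X$, $a/\mathfrak j$ and the metric of $\hat\eta$. This function is natural under diffeomorphisms. By the chain rule, an $(i+2)$-fold commutator of $\A$ with tangential fields is a sum of its differentials applied to Lie derivatives of the coefficients. It therefore has norm $O(N^i)$, and so do its commutators with up to $r_0$ further fields. Hence it maps $|\cdot|_{5/2}$ to $|\cdot|_{3/2}$ with norm $O(N^i)$. It acts on at most $m-i-2$ derivatives of $f$.

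Theorem \ref{basic} now gives
\[
\gamma^{1/2}\fN^m\le C_m\fN^m+C_{m,\gamma}\Big(N^{m+r_0}+\sum_{i=1}^mN^i\fN^{m-i}\Big).
\]
For $\gamma$ large in terms of $m$, induction yields $\fN^m\ls N^{m+r_0}$.

\emph{Normal estimates.} Let $\nu_i=\lceil3i/2\rceil$. We say that a term has weight $l$ if its weighted $L^2$ norm near $\Gamma$ is $O(N^{l+r_0})$. We show by induction on $i$, and for fixed $i$ on $|I|$, that $Z^I\pa_3^i\mathbf U$ has weight $|I|+\nu_i$. The case $i=0$ has just been proved. In the following count we omit $|I|$.

By \eqref{n1}, $\pa_3^i(\zeta_n,\pa_\gamma\zeta_n,Y\zeta_n)$ has weight $\nu_{i-1}+1\le\nu_i$. The function $\pa_3^i\pi$ has weight $\nu_i-1$. This follows from \eqref{n1} if $i=1$, and from \eqref{n2} and $\nu_i=\nu_{i-2}+3$ if $i\ge2$. The term $\pa_3^i(x_3Y^2\zeta_n)$ has the form $Z^{\le2}\pa_3^{\le i-1}Y\zeta_n$. Its weight is $2$ if $i=1$ and $\nu_{i-2}+3$ if $i\ge2$, that is, $\nu_i$ in both cases.

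Now apply $Z^I\pa_3^i$ to \eqref{n3}, cut off in $x_3$, and use the energy estimate of this wave equation. The first two terms on the right have the required weight. The errors from the cutoff are supported where all derivatives are tangential. The remaining terms with $i$ normal and $|I|$ tangential derivatives of $\mathbf U$ have bounded coefficients and are absorbed for large $\gamma$. All other terms are covered by the induction hypothesis.

Sobolev's embedding gives \eqref{high}. For $j=0$ the argument uses only finitely many derivatives. After enlarging $r$, we may take $N=1$ in it and obtain \eqref{low} by linearity.
\end{proof}

\section{Local well-posedness of \eqref{lag}}
The loss in \eqref{high} is proportional to $j$, with a factor less than $2$. That Newton's method tolerates such a loss was shown by {\L}ojasiewicz and Zehnder \cite{LoZ}. We give the argument in the form needed here.

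\begin{proof}[Proof of Theorem \ref{main1}]
For a compatible datum near $\fd$, Borel's construction gives a smooth $\eta^a$ such that $\Phi(\eta^a)$ vanishes to infinite order at $t=0$. We take $\eta^a(t)$ close to the identity and equal to $\eta_0$ for $|t|\ge\frac12$. We choose the cutoff parameters continuously, so that $\eta^a$ depends continuously on the datum.

For $\fd$ itself, \eqref{S} holds along $\eta^a$ on some interval $|t|\le2T_0\le\frac12$. Add to the coefficient \eqref{adef} a fixed nonnegative function of $t$ which vanishes for $|t|\le T_0$ and is a large constant for $|t|\ge2T_0$. This gives a stable basic state and does not change $\mathbb L$ for $|t|\le T_0$. Let $r$ be given by Proposition \ref{tame}.

We work on $[0,T]$ with $T\le T_0$. Residuals and corrections are flat at $t=0$. We extend them by zero to $t<0$, and by Seeley's operator to $t>T$, with support in $t\le\frac12$. All constants are then independent of $T$. Let $\mathcal S_N$ be the usual smoothing operators, built from a Schwartz kernel supported in $t\ge0$, so that they preserve vanishing in the past. By Schauder's estimates for \eqref{Hdef}, $\Phi$ and its first two differentials satisfy tame estimates with a fixed loss $r_1$. Put $s=r+r_1$.

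\emph{Existence.} Let $N_{i+1}=N_i^{7/4}$, $\eta^0=\eta^a$, and
\[
\mathbb L(\eta^i)w_i=-\Phi(\eta^i),\qquad\eta^{i+1}=\eta^i+\mathcal S_{N_{i+1}}w_i,\qquad\delta_i=\|\Phi(\eta^i)\|_{(r)} .
\]
We prove by induction that $\delta_i\le N_i^{-b}$ with $b=20s$. By \eqref{low},
\begin{equation}\label{incr}
\|\eta^{i+1}-\eta^i\|_{(j)}\le C_jN_{i+1}^j\delta_i .
\end{equation}
So, if $N_0$ is large, the iterates stay close to $\eta^a$ in $C^s$, and
\[
\|\eta^i\|_{(s+j)}+\|\Phi(\eta^i)\|_{(r+j)}\le C_jN_i^j,
\]
with $C_j$ independent of $i$ and $N_0$. Since $\frac74>\frac32$, \eqref{high} gives $\|(1-\mathcal S_{N_{i+1}})w_i\|_{(s)}=O(N_i^{-\infty})$. Splitting $\Phi(\eta^i)$ in the same way, we get
\[
\|w_i\|_{(s)}+\|\Phi(\eta^i)\|_{(r+1)}\le CN_{i+1}^s\delta_i+O(N_i^{-\infty}).
\]
The new residual consists of the truncation error, the quadratic Taylor remainder, and the term $(\Phi'-\mathbb L)w_i$, which is bilinear in $w_i$ and $\nabla\Phi_2(\eta^i)$. Hence
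\[
\delta_{i+1}\le CN_{i+1}^{2s}\delta_i^2+O(N_i^{-\infty})\le CN_{i+1}^{2s-8b/7}.
\]
As $8b/7-2s>b$, the induction closes for large $N_0$. It starts if $T$ is small, because $\Phi(\eta^a)$ is flat at $t=0$. The same inequality lets us replace $b$ by $8b/7-2s$ repeatedly, so $\delta_i=O(N_i^{-\infty})$. By \eqref{incr}, $\eta^i$ converges in $C^\infty$ to a solution.

The choice of $N_0$ and $T$ used only finitely many of the constants. It is therefore uniform on a neighborhood $\mathcal U$ of $\fd$. Each $C^j$ norm of the solution is locally bounded on $\mathcal U$.

\emph{Uniqueness and continuity.} Let $\eta+w$ be a second solution with the same datum. Then $w$ is flat at $t=0$. Suppose that $w=0$ up to time $t_0\in[0,T)$. On $[0,t_1]$, with $t_1$ slightly larger than $t_0$, \eqref{low} and interpolation give
\[
\|w\|_{(0)}\le C\|w\|_{(s)}^2\le C\|w\|_{(0)}\|w\|_{(2s)}.
\]
The last factor tends to zero as $t_1\downarrow t_0$. So $w=0$ beyond $t_0$, and uniqueness follows. Together with the local bounds and the Arzel\`a--Ascoli theorem, it implies continuity.

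\emph{The Lipschitz bound.} Let $w=\eta'-\eta''$. For a suitable $r'$ there is a smooth $w^a$ with the same Taylor series as $w$ at $t=0$ and $\|w^a\|_{(s)}\le C\|\fd'-\fd''\|_{(r')}$. Applying \eqref{low} to $w-w^a$ gives
\[
\|w\|_{(0)}\le C\|w\|_{(0)}\|w\|_{(2s)}+C\|\fd'-\fd''\|_{(r')}.
\]
By continuity, the first term on the right is absorbed after shrinking $\mathcal U$.
\end{proof}

\section{Ill-posedness when the condition \eqref{S} fails}
\begin{lemma}\label{packet}
Let $\eta$ be a smooth solution on $[0,T]$ with $\eta_0=\mathrm{id}$. Suppose that
\begin{equation}\label{U}
\D>0\quad\text{and}\quad a+\sqrt{\D}<0
\end{equation}
at a degenerate direction $(x_0,\xi)$. Then the homogeneous system \eqref{L}, with any lower order terms, has approximate solutions $(\zeta_h,\pi_h)$ on $[0,T]$ with errors $O(h^\infty)$. They vanish near $t=T$, their $C^j$ norms are $O(h^{-2j})$, and
\[
\int_{h^2\le x_3\le2h^2}|\zeta_h(0)|^2\,dx\ge ch^4 .
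\]
\end{lemma}
\begin{proof}
Use boundary normal coordinates $(x',x_3)$ which are Euclidean at $x_0=0$, with $\xi=e_1$. Then $\y(x_0)$ is a multiple of $e_2$. Put
\[
t=hs,\qquad x'=hy,\qquad x_3=h^2z,
\]
and factor $e^{ix_1/h^2}$ out of the unknowns. Since $\xi\cdot\y=\xi\cdot X=0$ at the base point, the operators $-ihY$ and $-ihX$ have formal expansions in nonnegative powers of $h$. Their leading terms are $k$ and $\X_0+\alpha s$, where $k$ and $\X_0$ are real linear forms in $(y,-i\pa_y)$ and $[k,\X_0]=-i\beta$. From now on $\rho,a,\alpha,\beta$ denote the values at the base point.

Multiply the interior equations by $h^2$. By Taylor's formula, and stationary phase for $K$, the system becomes a formal power series in $h$. Its coefficients are differential operators with polynomial coefficients in $(s,y,z)$. With $\Box=\rho\pa_s^2+\rho^2k^2$ and some $c'>0$, the leading operator sends $(\zeta,\pi)$ to
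\begin{equation}\label{model}
\begin{gathered}
\Box\zeta_1+i\pi,\qquad(\rho\pa_s^2+c'k^2)\zeta_2,\qquad\Box\zeta_3+\pa_z\pi,\qquad i\zeta_1+\pa_z\zeta_3,\\
\big(\pi+((\X_0+\alpha s)^2+a)\zeta_3\big)\big|_{z=0}.
\end{gathered}
\end{equation}
The first four expressions vanish for
\begin{equation}\label{hom}
\zeta=(if,0,-f)e^{-z},\qquad\pi=-\Box f\,e^{-z},\qquad f=f(s,y).
\end{equation}
The last one then equals $-P_0f$, where $P_0=\Box+(\X_0+\alpha s)^2+a$.

Let $\fc=\alpha/\beta$ and $\varkappa^2=\rho^2-\rho\fc^2=\D/\beta^2$. We have $e^{-i\fc sk}(\X_0+\alpha s)e^{i\fc sk}=\X_0$. Hence $P_0(e^{-\varsigma s}e^{i\fc sk}\varphi)=e^{-\varsigma s}e^{i\fc sk}\mathcal Q(\varsigma)\varphi$ for $\varphi=\varphi(y)$, where
\[
\mathcal Q(\varsigma)=\X_0^2+\varkappa^2\Big(k-\frac{i\rho\fc\varsigma}{\varkappa^2}\Big)^2+a+\frac{\rho^3\varsigma^2}{\varkappa^2}.
\]
After a metaplectic transformation, $k=y_1$ and $\X_0=i\beta\pa_{y_1}$. So $\mathcal Q(\varsigma)$ is a shifted harmonic oscillator in $y_1$, with eigenvalues
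\[
(2j+1)\sqrt{\D}+a+\rho^3\varsigma^2/\varkappa^2,\qquad j=0,1,\dots
\]
Its inverse is meromorphic in $\varsigma$, with values in the operators on the Schwartz space $\mathscr S(\R^2)$. By \eqref{U} there are $\varsigma_0>0$ and $0\ne\varphi_0\in\mathscr S$ with $\mathcal Q(\varsigma_0)\varphi_0=0$.

Let $\mathscr E$ be the span of the functions $s^je^{-\varsigma_0s}e^{i\fc sk}\varphi$ with $\varphi\in\mathscr S$, and let $\mathscr E'$ be the span of $z^le^{-z}\mathscr E$, $l\ge0$. These spaces are stable under differential operators with polynomial coefficients. Their elements decrease rapidly on $s,z\ge0$. We claim that \eqref{model} can be solved in $\mathscr E'$ for any interior sources in $\mathscr E'$ and boundary source in $\mathscr E$.

First, $\Box$ and $\rho\pa_s^2+c'k^2$ are bijections of $\mathscr E$. Indeed, they are products of factors $\pa_s+i\nu k$ with real $\nu$, the operator $-\varsigma_0+i(\fc+\nu)k$ is invertible on $\mathscr S$, and $\pa_s$ is locally nilpotent on polynomials. So the interior equations reduce to an equation for $(\pa_z^2-1)\pi$, which is solvable in $\mathscr E'$. Second, $P_0$ maps $\mathscr E$ onto itself, because a preimage of $s^je^{-\varsigma_0s}e^{i\fc sk}\varphi$ is
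\[
(-1)^jj!\,\operatorname*{Res}_{\varsigma=\varsigma_0}\ (\varsigma-\varsigma_0)^{-j-1}e^{-\varsigma s}e^{i\fc sk}\mathcal Q(\varsigma)^{-1}\varphi .
\]
So the boundary equation can be met by adding a term \eqref{hom}. This proves the claim.

Starting from \eqref{hom} with $f=e^{-\varsigma_0s}e^{i\fc sk}\varphi_0$, we can now solve the system to all orders in $h$. Borel summation and a fixed cutoff near $(0,x_0)$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that Definition \ref{wp} holds on an open set $\mathcal U\ni\fd$, with exponent $\theta>\frac12$ in (3). By assumption, $\D\ge0$ and $a+\sqrt{\D}\le0$ at some degenerate direction $(x_0,\xi)$.

We first make both inequalities strict. Every tangent field on $\Gamma$ is the trace of a divergence free field of the form $\curl(x_3\mathbf A)$. Since $H(x_0)\ne0$, there is such a field $B'$ with $B'(x_0)=0$ and $\xi\cdot[B',H](x_0)\ne0$. Add a small multiple of $B'$ to $B_0$, with the sign which increases $|\xi\cdot[B,H]|$. Restore the pressure balance by changing $\rho_0$ on $\Gamma$. This changes neither $\rho_0(x_0)$ nor $\pa_tH$, so now $\D>0$. A small change of $\pa_n\rho_0$ then gives $a+\sqrt{\D}<0$. By Lemma \ref{compat}, we obtain a datum in $\mathcal U$ which satisfies \eqref{U}. Let $\eta$ be its solution.

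Apply Lemma \ref{packet} to the adjoint of the linearized system at $\eta$. Take $0\le\chi\in C_c^\infty(0,\infty)$ with $\chi=1$ on $[1,2]$, and a large $N$. Let $v_h$ be the real or the imaginary part of $h^N\chi(x_3/h^2)\zeta_h(0)$, chosen so that
\[
\Big|\int_\Omega\rho_0v_h\cdot\zeta_h(0)\,dx\Big|\ge ch^{N+4}.
\]
Replace $u_0$ by $u_0+v_h$. The new datum is compatible, because $v_h$ vanishes near $\Gamma$, and $\|v_h\|_{(j)}\ls h^{N-2j}$.

Fix $m$ with $\theta'=2\theta(1-r_1/m)>1$. If $N$ is large and $h$ is small, the new datum lies in $\mathcal U$, and its solution $\eta+w$ satisfies $\|w\|_{(m)}\le1$ by (2). By (3), $\|w\|_{(0)}\ls h^{\theta(N-2r)}$. Taylor's formula and interpolation give
\[
\|\mathbb L(\eta)w\|_{(0)}\ls\|w\|_{(r_1)}^2\ls h^{\theta'(N-2r)}.
\]
Since $w(0)=0$ and $\pa_tw(0)=v_h$, Green's formula on $[0,T]$ yields
\[
ch^{N+4}\le\Big|\int_\Omega\rho_0v_h\cdot\zeta_h(0)\,dx\Big|\ls h^{\theta'(N-2r)}+O(h^\infty).
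\]
For large $N$ this fails as $h\to0$.
\end{proof}

\end{document}
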